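\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand\E{\mathcal E}
\newcommand\D{\mathcal D}
\newcommand\M{\mathcal M}
\newcommand\LL{\mathcal L}
\newcommand\La{\Lambda}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\Av{\mathbf E}
\newcommand\w{\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title{Primes of bad reduction of cubic surfaces with rational periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Allcock, Carlson and Toledo attached to a smooth cubic surface a period point in the complex $4$-ball. Suppose that this point is spanned by a primitive Eisenstein vector of norm $-N$. We determine from this vector the primes $p\nmid 6N$ at which the surface has bad reduction. We then prove that for large $N$ there are at least $N^{1/(\log\log N)^{C}}$ bad primes, unless the surface is a cyclic triple cover of the plane. In that case no prime other than $3$ is bad.
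\end{abstract}

\section{Introduction}

Put $\w=e^{2\pi i/3}$, $\theta=\w-\bar\w$, $\E=\Z[\w]$ and $K=\Q(\w)$. Let $\La$ be the unimodular hermitian $\E$-lattice of signature $(4,1)$. We write $(x,y)$ for its form, linear in $x$, and $|x|^2=(x,x)$. Let $\D$ be the ball of negative lines in $\La\otimes_\E\C$, and let $X$ be its quotient by the unitary group $\Gamma$ of $\La$. A \emph{root} is a vector of norm $1$, and its \emph{mirror} is its orthogonal complement in $\D$.

Let $S$ be a smooth cubic surface. The cyclic triple cover of $\mathbb P^3$ branched along $S$ has an intermediate Jacobian $J(S)$, which is a principally polarized abelian fivefold with an action of $\E$ of signature $(4,1)$. The coarse moduli space of such fivefolds is $X$. By \cite{ACT}, the period map $S\mapsto J(S)$ identifies the affine moduli space $\M$ of smooth cubic surfaces with the complement in $X$ of the image of the mirrors. Achter \cite[Theorem 5.7]{Ach} proved an integral version. Over $\E[1/6]$, the stack of smooth cubic surfaces is isomorphic to the stack of those fivefolds which do not split off an elliptic curve.

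We say that $S$ has \emph{rational periods} if its period point is spanned by a primitive vector $v\in\La$, and we call $N=-|v|^2$ the \emph{level} of $S$. These surfaces are dense in $\M(\C)$, and there are finitely many of each level. Carlson and Toledo \cite{CT} showed that they are the surfaces for which $J(S)$ is isogenous to $E^5$, where $E=\C/\E$. In particular, they are defined over $\overline\Q$.

A surface over $\overline\Q$ has \emph{good reduction} at an embedding $\overline\Q\to\overline\Q_p$ if it can be given by a cubic form over $\overline\Z_p$ with smooth reduction. The prime $p$ is \emph{bad} if this fails for some embedding. Thus a bad prime stays bad over every extension of the ground field. We study how the bad primes depend on $v$.

\section{Statement of the main result}

Let $L=v^\perp\subset\La$. This is a positive definite lattice of rank $4$ and determinant $N$. It has no roots, since $S$ is smooth. We write $x\in\La\otimes_\E\C$ as a pair $(r,c)$, where $r$ is its projection to $L\otimes_\E\C$ and $c=(x,v)$. Then
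\[
|x|^2=|r|^2-|c|^2/N,\qquad \La=\{(r,c)\in L^\vee\oplus\E: c\equiv\chi(r)\bmod N\}
\]
for a surjection $\chi\colon L^\vee\to\E/N$ with kernel $L$. Put
\[
U=U_N=\{a/\bar a: a\in(\E/N)^\times\}.
\]

Fix an embedding $\overline\Q\to\overline\Q_p$ and normalize $v_p(p)=1$. Let $O$ be the ring of integers of a sufficiently large finite extension of $\widehat{\Q_p^{\rm nr}}$, so that $E$ and $J(S)$ extend to abelian schemes over $O$. A \emph{root modulo $p$} is an $\E$-linear homomorphism $f\colon E\to J(S)$ of special fibres with $f^\dagger f=1$. Here $\dagger$ is the adjoint for the principal polarizations. Let $\mathfrak a_f\subset O$ be the smallest ideal modulo which $f$ lifts, and set
\[
i_p(S)=\tfrac16\sum_f v_p(\mathfrak a_f).
\]
For $p\ge5$, Achter's theorem says that the reduction of $S$ is good exactly when there is no root modulo $p$, that is, when $i_p(S)=0$.

\begin{theorem}\label{th:formula}
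Let $S$ have rational periods and level $N$, and let $p\nmid 6N$. If $p\equiv1\pmod 3$, then $p$ is not bad. If $p\equiv2\pmod3$, choose $\xi\in\E/N$ with $\xi\bar\xi=-p$. Then the mean of $i_p(S)$ over all embeddings is
\[
\frac1{6|U|}\sum_{(u,r,\gamma)}\bigl(1+v_p(\gamma)\bigr),
\]
where $(u,r,\gamma)\in U\times L^\vee\times\E$ runs over the solutions of
\[
N|r|^2+p|\gamma|^2=N,\qquad \gamma\xi\equiv u\chi(r)\pmod N.
\]
In particular, every bad prime is at most $\max(3,N)$.
\end{theorem}

These equations may have no solution for any $p$, even when $N$ is large. Call $S$ \emph{cyclic} if it has an equation $w^3+P(x,y,z)=0$. Bolbachan \cite{Bol} computed the periods of the cyclic surfaces. They fill a totally geodesic disc, and they are rational exactly when the period $\tau$ of the curve $P=0$ lies in $K$. This curve then has potentially good reduction everywhere, so $S$ has no bad prime other than $3$. Our main result is that every other surface of large level has many bad primes.

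\begin{theorem}\label{th:main}
There are absolute constants $C$ and $N_0$ with the following property. A smooth non-cyclic cubic surface with rational periods and level $N\ge N_0$ has at least
\[
\exp\bigl(\log N/(\log\log N)^{C}\bigr)
\]
bad primes.
\end{theorem}

\begin{corollary}
For each $s$, only finitely many non-cyclic cubic surfaces with rational periods have at most $s$ bad primes. For large $s$, their levels satisfy $\log N\le(\log s)(\log\log s)^{O(1)}$.
\end{corollary}

Neither the primes nor the degree of the field of definition are prescribed here. We do not obtain a fixed power of $N$ in Theorem~\ref{th:main}, and we do not treat other kinds of complex multiplication.

Theorem~\ref{th:formula} is a formula of the kind found by Gross and Zagier \cite{GZ}. Its short proof follows their method, as developed for unitary groups in \cite{KR,BHY}; see \cite{RV} for the parallel question in genus two. Theorem~\ref{th:main} is in the spirit of Ih's conjecture on integral special points \cite{BIR}. Habegger \cite{Hab} proved that only finitely many singular moduli are units, and Herrero, Menares and Rivera-Letelier \cite{HMR} allowed a fixed finite set of primes. A uniform version of their statement was conjectured by Campagna \cite{Cam}. In higher dimension, the closest work is that of Habegger and Pazuki \cite{HP} on everywhere good reduction of CM curves of genus two with a fixed real quadratic field.

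From \cite{Hab,HP} we take the plan of comparing a lower bound for the height with upper bounds for its local terms. We estimate these terms, uniformly in $p$, by counting vectors in $L^\vee$. No equidistribution of Galois orbits is used. The cusp needs separate treatment, because for cyclic surfaces it accounts for the growth of the height.

Below, $N$ is large in all estimates, and implied constants are absolute unless another dependence is indicated. The symbol $\LL$ denotes a bounded power of $\log\log N$, which may change from line to line. From now on $\tau$ is the divisor function. For $m\le N^{O(1)}$ we use freely that $\tau(m)=N^{o(1)}$ and $\sum_{d|m}\tau(d)^{O(1)}/d\ll\LL$.

\section{Hermitian lattices}

We begin with the lattice property which singles out the cyclic surfaces.

\begin{lemma}\label{lem:disc}
Let $M\subset\La$ be a primitive sublattice of signature $(1,1)$ containing a nonzero isotropic vector. If its disc $\D(M)\subset\D$ meets no mirror, then all points of $\D(M)$ are periods of cyclic surfaces.
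\end{lemma}

\begin{proof}
Take a primitive isotropic $e\in M$. Since $\La$ is unimodular and $\tr\colon\E\to\Z$ is onto, there is an isotropic $e'\in\La$ with $(e',e)=1$. The complement of $e,e'$ is definite and unimodular of rank $3$, so it is $\E^3$. The space $M\otimes K$ is spanned by $e$ and $e'+z$ for some $z\in K^3$.

For each $\lambda\in\E^3$ there is a root of the form $\lambda+e'+ae$. Its projection to $M\otimes K$ has norm $1-|\lambda-z|^2$, and if this is positive then its mirror meets $\D(M)$. So $z$ has distance at least $1$ from $\E^3$. The squared covering radius of $\E$ is $1/3$, attained only at $\pm\theta^{-1}+\E$. Changing $e'$ and the signs of the basis vectors, we get $z=(1,1,1)/\theta$. Hence all such $M$ form one $\Gamma$-orbit. The disc of \cite[Section 2]{Bol} comes from such a lattice and consists of periods of cyclic surfaces.
\end{proof}

For $r\in L^\vee$, let $g(r)$ be the largest positive divisor of $N$ which divides $\chi(r)$. For $g|N$ put
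\[
L_g=\{r\in L^\vee: g|\chi(r)\},\qquad n=\frac N{\gcd(N,g^2)},\qquad q=\frac{g^2}{\gcd(N,g^2)}.
\]
Then $q|g$, $\gcd(q,n)=1$ and $g/N=q/(gn)$. Write $m^{(n)}$ for the part of $m$ prime to $n$, and $\rho_n(m)$ for the number of ideals of $\E$ of norm $m^{(n)}$.

Fix $\xi\in(\E/N)^\times$; our bounds will not depend on it. For $m>0$, let $W(r,m)$ be the proportion of $u\in U$ for which some $\gamma\in\E$ satisfies $|\gamma|^2=m$ and $\gamma\xi\equiv u\chi(r)\pmod N$.

\begin{lemma}\label{lem:weight}
Let $g=g(r)$. Then $W(r,m)=0$ unless $g^2|m$, and in that case
\[
W(r,m)\ll\LL\,\frac q{gn}\,\rho_n(m/g^2).
\]
\end{lemma}

\begin{proof}
If $u\in U$ fixes $\chi(r)$, then $u\equiv1$ modulo $N_1$, where $N_1$ is $N/g$, or $N/3g$ when $3$ divides $N/g$. At split primes this uses $u\bar u=1$. The map $U\to U_{N_1}$ is onto and $|U_{N_1}|\ge\varphi(N_1)$. So each $\gamma$ serves a proportion $\ll\LL g/N$ of $U$.

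The congruence forces $g|\gamma$. If a split prime $\ell$ divides $n$, then it divides $N/g$, so a specified prime above $\ell$ does not divide $\gamma/g$. Hence the ideal $(\gamma/g)$ is determined by its norm at all primes dividing $n$. There are therefore at most $6\rho_n(m/g^2)$ choices of $\gamma$.
\end{proof}

By a \emph{hermitian polynomial} we mean a polynomial in $\Z[x,y]$ of the form
\[
F(a)=A|a|^2+\tr(Ba)+A',\qquad a=x+y\w,\quad A\ne0.
\]
We put $\Delta(F)=|B|^2-AA'$. If $F$ is primitive, then
\begin{equation}\label{eq:zeros}
\#\{a\bmod k: k|F(a)\}\le k\,\tau(k)^2.
\end{equation}
Indeed, let $k=\ell^j$ be a prime power. If $F$ is constant modulo $\ell$, there are no zeros. If its gradient vanishes nowhere modulo $\ell$, Hensel's lemma applies. Otherwise a translation reduces the congruence to $|a|^2\equiv{\rm const}$, which has at most $2(j+1)\ell^j$ solutions.

\begin{lemma}\label{lem:sieve}
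Let $F$ be a hermitian polynomial with content $D$, with $\Delta(F)\ne0$ and with coefficients $N^{O(1)}$. For $n|N$ and $N^{1/20}\le Y\le N$,
\[
\sum_{|a|\le Y,\ F(a)\ne0}\rho_n(|F(a)|)\ll\LL\,\tau(D^{(n)})\,Y^2.
\]
\end{lemma}

\begin{proof}
We use the following case of Henriot's bound \cite[Corollary 2 and the preceding remark]{Hen}. Let $f\in\Z[x]$ be a primitive irreducible quadratic with coefficients $N^{O(1)}$ and with $\nu(\ell)$ zeros modulo each prime $\ell$. Let $\varrho$ be multiplicative with $0\le\varrho\le\tau$. Then
\begin{equation}\label{eq:henriot}
\sum_{|x|\le2Y}\varrho(|f(x)|)\ll\LL\,Y\exp\sum_{\ell\le Y}\frac{(\varrho(\ell)-1)\nu(\ell)}\ell .
\end{equation}

For fixed $y$ write $F=DD_yf_y(x)$ with $f_y$ primitive. Then $DD_y|A$. Since $F/D$ is primitive, the condition $d|D_y$ confines $y$ to one class modulo $d$. Therefore
\begin{equation}\label{eq:content}
\sum_{|y|\le2Y}\tau(D_y)\ll\sum_{d|A}(Y/d+1)\ll\LL Y.
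\end{equation}
Let $\varrho$ agree with $\tau$ at the primes dividing $A$ but not $n$, and with $\rho_n$ at all other primes. Then $\rho_n(|F|)\le\tau(D^{(n)})\tau(D_y)\varrho(|f_y|)$.

Let $\delta_y$ be the discriminant of $F$ in $x$, and let $\psi_y$ be the primitive character of $\Q(\sqrt{-3\delta_y})$. For $\ell\nmid6NA\delta_y$ we have $(\varrho(\ell)-1)\nu(\ell)=(\frac{-3}\ell)+\psi_y(\ell)$. So if $\delta_y$ is not a square, the bound \eqref{eq:henriot} for $f_y$ is $\ll\LL Y\exp\sum_{\ell\le Y}\psi_y(\ell)/\ell$.

This exponential is $\ll\LL$ for all but $O(N^{1/40})$ characters. To see this, let $H=N^{O(1)}$ bound both $Y$ and the conductors, and fix a small $\eta>0$. For $(10\log H)^{1/\eta}\le z\le H$ put $j=\lceil2\log H/\log z\rceil$. The large sieve gives
\[
\sum_\psi\Bigl|\sum_{z<\ell\le2z}\frac{\psi(\ell)}\ell\Bigr|^{2j}\ll(2z)^j\,j!\,z^{-j}\le z^{\eta j}.
\]
Thus the inner sum exceeds $z^{-\eta}$ in absolute value for $\ll z^{3\eta j}\le H^{9\eta}$ characters. Let $z$ run over powers of $2$. The primes below $(10\log H)^{1/\eta}$ contribute only a factor $\LL$, and the claim follows.

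Finally, $3\delta_y=12\Delta(F)-(3Ay+y_0)^2$ for an integer $y_0$. For a given $d$, the equation $w^2+3dz^2=12\Delta(F)\ne0$ has $N^{o(1)}$ integer solutions of size $N^{O(1)}$. So at most $N^{1/40+o(1)}$ values of $y$ give a square $\delta_y$ or an exceptional character. We use the divisor bound for these values and \eqref{eq:content} for the others.
\end{proof}

For each $g|N$ choose a shortest nonzero vector $r_g\in L_g$, and put $\mu=|r_g|^2$. Since $\det L_g=g^2/N$, Minkowski's theorem gives $\mu\ll(g^2/N)^{1/4}$.

Lift vectors of $L_g$ to pairs $(r,c)\in\La$; then $g|c$. Their Gram matrix is thus an integral matrix plus a matrix of rank at most one with entries in $(q/n)\E$. Hence all its minors lie in $n^{-1}\E$. In particular $\alpha=n\mu$ is a positive integer. For $\varepsilon\in\{0,1\}$, the function
\[
F(r)=n|r|^2-\varepsilon n
\]
is then a hermitian polynomial in $a$ on each coset $\{r+ar_g\}$ of $\E r_g$ in $L_g$. Its content $D$ divides $\alpha$ and $\theta n(r,r_g)$.

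\begin{lemma}\label{lem:count}
Let $0<R\le2$ and let $k$ be prime to $n$. The following hold for vectors $r\in L_g$.
\begin{enumerate}
\item Let $d|\alpha$ be prime to $n$. The number of cosets other than $\E r_g$ which meet the ball $|r|^2\le R$ and have $d|D$ is $\ll R\alpha/d$. In particular, this ball contains $\ll R^2n$ vectors outside $\E r_g$.
\item For $0<\delta\le1$, there are $\ll n\delta^{1/16}$ vectors with $1<|r|^2\le1+\delta$.
\item There are $\ll N^{o(1)}nk^{-1/32}$ vectors with $|r|\le1$, $F(r)\ne0$ and $k|F(r)$.
\item Suppose $g\le N^{1/100}$, $k\le N^{1/50}$ and $R\ge N^{-1/20}$. If $\varepsilon=0$, let $\mathcal B$ consist of the $r\notin\E r_g$ with $|r|^2\le R$. If $\varepsilon=1$, let $R=1$ and let $\mathcal B$ consist of the $r$ with $|r|<1$. Then
\[
\sum_{r\in\mathcal B,\ k|F(r)}\rho_n(|F(r)|/k)\ll\LL\,R^2n\,\tau(k)^5/k.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
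(1) These cosets lie in the sublattice defined by $d|\theta n(r,r_g)$. Take a Gram determinant of independent vectors of this sublattice, the first being $r_g$. It lies in $n^{-1}\Z$. Expansion along the first row shows that it also lies in $(d/3n^2)\Z$. So it is at least $d/3n$.

After projection to $r_g^\perp$, every sublattice therefore has determinant at least $d/3\alpha$. If the projected vectors in the ball generate a lattice of rank $i\ge1$, their number is $\ll R^i\alpha/d\ll R\alpha/d$. This is the first assertion. If the ball has a nonzero vector, then $\mu\le R$, and each coset has $\ll R/\mu$ points in the ball. This gives the second assertion. For $R\ge1$ the coset $\E r_g$ may be included in the count, since $d\le\alpha$.

(2) If there is such a vector, then $n\ge1/\delta$. If $\mu\ge\delta^{1/8}$, the whole ball has $\ll\delta^{-1/2}\le n\delta^{1/2}$ vectors. Otherwise each of the $O(\alpha)$ cosets has $\ll\delta/\mu+\mu^{-1/2}$ points in the shell, and the total is $\ll n(\delta+\mu^{1/2})$.

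(3) If there is such a vector, then $k\le n$. If $\mu\ge k^{-1/8}$, the ball has $\ll k^{1/2}\le nk^{-1/2}$ vectors. So assume $Y=\mu^{-1/2}>k^{1/16}$. By (1), the cosets with $\gcd(k,D)\ge\sqrt k$ contribute $\ll\tau(k)n/\sqrt k$.

On any other coset, the primitive polynomial $F/D$ must vanish modulo a divisor $k'\ge\sqrt k$ of $k$. If $k'$ has a prime factor $\ell>k^{1/32}$, this leaves $\ll Y^2(1/\ell+1/Y)$ points. If not, $k'$ has a divisor between $k^{1/32}$ and $k^{1/16}$, to which we apply \eqref{eq:zeros}. In both cases we get $\ll N^{o(1)}Y^2k^{-1/32}$ points on each of $O(\alpha)$ cosets.

(4) On every coset meeting $\mathcal B$ we have $\Delta(F)\ne0$, since the minimum of $F$ on the corresponding complex line is not zero. Choose a representative in $\mathcal B$ and put $d=D^{(n)}$. By \eqref{eq:zeros}, the condition $k|F$ selects at most $k\gcd(k,d)\tau(k)^2$ classes $a_0\bmod k$. On each class, $F(a_0+ka)/k$ is a hermitian polynomial whose content divides $kD$. Its variable ranges over a disc of radius $\asymp k^{-1}\sqrt{R/\mu}\ge N^{1/20}$. By Lemma~\ref{lem:sieve}, the coset contributes
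\[
\ll\LL\,\frac R{\mu k}\,\tau(k)^3\,\tau(d)\gcd(k,d).
\]
Now apply (1) and the bound $\sum_{d|\alpha}\tau(d)\gcd(k,d)/d\ll\LL\tau(k)^2$.
\end{proof}

The next proposition contains the estimates needed at a finite prime, near a mirror and near the cusp, in that order.

\begin{proposition}\label{prop:sums}
There is an absolute $\kappa>0$ such that the following hold.
\begin{enumerate}
\item Let $p$ be a prime, let $a=v_p(N)$ and let $b\ge1$ be a power of $p$. Then
\[
\sum_{|r|<1,\ p^a|\chi(r)}W\bigl(r,N(1-|r|^2)/b\bigr)\ll\LL\,\tau(b)^5/b+N^{-\kappa}.
\]
\item For fixed $\eta>0$,
\[
\sum_{1<|r|^2\le1+N^{-\eta}}W\bigl(r,N(|r|^2-1)\bigr)\ll_\eta N^{-\eta/17}.
\]
\item We have
\[
\sum_{|r|\le1,\ r\notin\E r_{g(r)}}|r|^{-2}\,W(r,N|r|^2)\ll\LL.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We group the terms by $g=g(r)$, which takes $N^{o(1)}$ values, and apply Lemma~\ref{lem:weight}. Statement (2) follows at once from Lemma~\ref{lem:count}(2).

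For (1), take $\varepsilon=1$ and $k=bq$. This $k$ is prime to $n$ because $p^a|g$, and $m/g^2=|F(r)|/k$. If $b,g\le N^{1/100}$, then by Lemma~\ref{lem:count}(4) the contribution of $g$ is $\ll\LL\tau(b)^5\tau(g)^5/(bg)$. These bounds add up to $\ll\LL\tau(b)^5/b$. In the other cases, Lemma~\ref{lem:count}(3) bounds the contribution by
\[
N^{o(1)}(q/g)(bq)^{-1/32}\le N^{o(1)}(bg)^{-1/32}.
\]

For (3), take $\varepsilon=0$ and $k=q$, and split the sum into $O(\log N)$ ranges $R/2<|r|^2\le R$. If $R<N^{-1/20}$, the pair $(g,R)$ contributes $\ll N^{o(1)}R$ by Lemma~\ref{lem:count}(1). If $g>N^{1/100}$, the geometric mean of the bounds in parts (1) and (3) of that lemma gives $\ll N^{o(1)}g^{-1/64}$. For the remaining pairs, part (4) gives $\ll\LL R\tau(g)^5/g$. The total is $\ll\LL$.
\end{proof}

\section{Abelian varieties}

For $u\in U$, let $\La_u=\{(r,c)\in L^\vee\oplus\E:c\equiv u\chi(r)\bmod N\}$. This lattice is unimodular. Give $\La_u\otimes\mathbb R$ the complex structure $(r,c)\mapsto(ir,-ic)$. The quotient by $\La_u$ is a principally polarized abelian variety $A_u$, with Riemann form $\frac2{\sqrt3}(|r|^2+|c|^2/N)$. With the appropriate choice of generator of the covering group, $A_1=J(S)$.

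The $\E$-linear homomorphisms $E\to A_u$ are the maps $z\mapsto(zl,0)$ for $l\in L$, and the adjoint $l^\dagger$ sends $(r,c)$ to the inner product of $r$ with $l$. There is also an anti-linear homomorphism $\pi\colon A_u\to E$, given by
\[
\pi(r,c)=\bar c,\qquad \pi^\dagger(z)=(0,N\bar z).
\]

The variety $A_u$ is the quotient of $(L\otimes_\E E)\times E$ by the subgroup
\[
\{(l_0\otimes t,\overline{ut}):t\in E[N]\},
\]
where $l_0=Nr_0$ and $\chi(r_0)=1$. An element of ${\rm Gal}(\overline\Q/K)$ which acts on $E[N]$ by $a$ therefore carries $A_u$ to $A_{u\bar a/a}$. By the theory of complex multiplication, every $a\in(\E/N)^\times$ occurs up to a unit of $\E$. Also, $(r,c)\mapsto(r,\w c)$ identifies $A_u$ with $A_{\w u}$. Hence $A_u=J(S_u)$ for a conjugate $S_u$ of $S$, and averaging over the conjugates over $K$ is the same as averaging over $U$. We denote this average by $\Av$.

\begin{lemma}\label{lem:height}
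The stable Faltings height satisfies $h_F(J(S))\gg\log N$.
\end{lemma}

\begin{proof}
An abelian variety isogenous to $E^5$ is, without its polarization, a product of elliptic curves $E_j$ \cite{Lan}. Let $f_j$ be the conductor of ${\rm End}(E_j)$, and put $f=\prod f_j$. Multiplication by the complex number $f\w$ on the tangent space is then an endomorphism. It acts by $(r,c)\mapsto(f\w r,f\bar\w c)$. So $(r,c)\mapsto(0,f\theta c)$ preserves $\La$, which gives $f\ge N/3$. By \cite{NT}, $h_F(E_j)=\frac12\log f_j+O(\log\log3f_j)$. It remains to sum over $j$.
\end{proof}

Now fix an embedding $\overline\Q\to\overline\Q_p$ and write $N=p^aN'$ with $p\nmid N'$. If $p$ splits in $K$, the special fibre of $E$ has no nonzero anti-linear endomorphisms. Otherwise these endomorphisms form a module $\E s_0$. For $p\ne3$, the generator $s_0$ is the Frobenius, of degree $p_0=p$. For $p=3$ it is an automorphism of order $4$, of degree $p_0=1$. On $E[N']$ we have $s_0(t)=\overline{\xi t}$ for a unit $\xi$ of $\E/N'$, and $\xi\bar\xi=-p_0$.

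Let $f$ be a root of $A_u$ modulo $p$. For $l\in L$, the endomorphism $l^\dagger f$ commutes with $\E$, so it lies in $\E$. Hence $l^\dagger f=(r,l)$ for some $r\in L^\vee$. Write $\pi f=\bar\gamma s_0$, with $\gamma=0$ if $p$ splits. Since $\pi^\dagger\pi/N$ is the projection to the line of $v$, we get
\begin{equation}\label{eq:root}
f=r+N^{-1}\pi^\dagger\bar\gamma s_0,\qquad N|r|^2+p_0|\gamma|^2=N.
\end{equation}
Choose $l_u\in L$ with $(\,\cdot\,,l_u)\equiv u\chi\pmod N$. On $A_u[N]$, the map $\pi$ is $l_u^\dagger$ followed by complex conjugation. Composing with $f$ on the torsion prime to $p$ gives
\begin{equation}\label{eq:glue}
\gamma\xi\equiv u\chi(r)\pmod{N'}.
\end{equation}

We shall use Grothendieck--Messing theory \cite{Mes} in the following form. Let $\mathfrak b\subset O$ be an ideal of valuation greater than $1/(p-1)$. A homomorphism $f$ of abelian schemes, defined modulo $\mathfrak b$, has an obstruction $o(f)$. This is an $O$-linear map from the Hodge filtration of the source to the Lie algebra of the target, and it is additive and functorial in $f$. The homomorphism lifts modulo $\mathfrak a\subset\mathfrak b$ if and only if $o(f)\equiv0\pmod{\mathfrak a}$. In particular, if a nonzero multiple of $f$ lifts to $O$, then so does $f$.

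For inert $p\ge5$, the curve $E$ has a model over $\Z_{p^2}$ and $s_0$ is defined modulo $p$. An anti-linear lift modulo $p^2$ would vanish on the Lie algebra, which is impossible in degree $p$. So $v_p(o(s_0))=1$.

\begin{proof}[The proof of Theorem~\ref{th:formula}]
Here $N'=N$. If $\gamma=0$, then \eqref{eq:root} and \eqref{eq:glue} make $r$ a root of $L$, which is impossible. So a split $p$ is not bad.

Let $p$ be inert. A root modulo $p$ is determined by the pair $(r,\gamma)$, and this pair solves the equations of the theorem. Conversely, for any solution, \eqref{eq:glue} shows that $Nr+\pi^\dagger\bar\gamma s_0$ kills $E[N]$. So \eqref{eq:root} defines a root $f$. Since $p\nmid N$, the root $f$ lifts exactly as far as $\bar\gamma s_0$ does, that is, modulo $p^{1+v_p(\gamma)}$. Averaging over $u$ gives the formula. Any two choices of $\xi$ differ by an element of $\pm U$, so the sum does not depend on this choice.
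\end{proof}

For Theorem~\ref{th:main} we also need the primes dividing $6N$. Let $k_p(u)$ be the largest value of $v_p(\mathfrak a_f)$ over the roots $f$ of $A_u$ modulo $p$, with $k_p(u)=0$ if there are none.

\begin{proposition}\label{prop:finite}
Uniformly in $p$ and in the embedding,
\[
\Av k_p\cdot\log p\ll\LL\,\frac{\log p}p+N^{-\kappa}\log N.
\]
\end{proposition}

\begin{proof}
Let $f$ be a root with $k=v_p(\mathfrak a_f)$. We may assume that $k>2/p$ if $p\ge5$, and that $k$ exceeds a large absolute constant if $p\le3$. Put $\mathfrak b=\mathfrak a_f+(p)$ in the first case and $\mathfrak b=(p^2)$ in the second. If $\gamma=0$, then $Nf=Nr$ lifts to $O$. So $f$ lifts, and $L$ has a root. Thus $\gamma\ne0$, and $p$ is not split.

We claim that $\Lie(\pi)$ has valuation at least $a-2/p$ for $p\ge5$, and at least $a-O(1)$ for $p\le3$. The homomorphism $\beta=l_u^\dagger+\pi$ maps $\La_u$ into $\Z+N\E$. So it factors through the natural isogeny $j\colon\C/(\Z+N\E)\to E$. The dual isogeny $\hat j$ has a cyclic kernel of order $N$. The valuation of $\Lie(\hat j)$ is the sum of the valuations of the nonzero points of this kernel in the formal group of $E$.

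That formal group is a Lubin--Tate group for $\E\otimes\Z_p$. A point of order $p^i$ has valuation $1/(p^{2i}-p^{2i-2})$ for inert $p$, and $O(3^{-2i})$ for $p=3$. The sum is therefore at most $p/(p^2-1)\le2/p$ for inert $p$, and is bounded for $p=3$. Since $j\hat j=N$ and $\w\beta-\beta\w=\theta\pi$, the claim follows.

Now $o(\bar\gamma s_0)=\Lie(\pi)\,o(f)$. For $p\ge5$ this gives
\[
v_p(\gamma)+1\ge a-2/p+k.
\]
So the integer $i=v_p(\gamma)-a$ is nonnegative, and $k\le i+2$. For $p\le3$, a fixed multiple of $s_0$ is defined modulo $p^2$, and its obstruction is nonzero. The same computation gives $i=\lfloor v_p(\gamma)\rfloor-a\ge k-O(1)$.

In both cases $p^{-a}\bar\gamma s_0$ is defined modulo $\mathfrak b$. By \eqref{eq:root}, so is $N'r$. Its multiple $Nr$ lifts to $O$, and hence $N'r\in L$. In other words, $p^a|\chi(r)$.

Let $0\le i'\le i$. Both $\gamma/p^{i'}$ and $\chi(r)$ vanish modulo $p^a$. By \eqref{eq:glue}, we get $(\gamma/p^{i'})\xi'\equiv u\chi(r)\pmod N$ for a unit $\xi'$ depending only on $i'$ and the embedding. Thus $u$ is counted in Proposition~\ref{prop:sums}(1) with $b=p_0p^{2i'}$, and $b\le N$. Since $k\ll i+1$,
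\[
\Av k_p\ll\frac1p+\sum_{b=p_0p^{2i'}\le N}\Bigl(\LL\frac{\tau(b)^5}b+N^{-\kappa}\Bigr).
\]
This gives the stated bound.
\end{proof}

We turn to the infinite place. Define
\[
d(u)=\min_{(r,c)}\frac{|c|^2}N,\qquad y(u)=\max_{(r,c)}\frac N{|c|^2}=\max_{(r,c)}\frac1{|r|^2},
\]
where the minimum is over the roots of $\La_u$ and the maximum is over its nonzero isotropic vectors. The first number measures the distance from the period point to the nearest mirror. The second measures its depth in the cusp. Let $t(S)$ be the least value of $|\det M|$ over the primitive sublattices $M\subset\La$ of rank $2$ which contain $v$ and a nonzero isotropic vector.

\begin{proposition}\label{prop:infinite}
We have $\Av\log^+(1/d)=o(\log N)$ and $\Av y\ll\LL+t(S)^{-1/2}\log N$.
\end{proposition}

\begin{proof}
Always $d\ge1/N$. By Proposition~\ref{prop:sums}(2), for each $\eta>0$ the proportion of $u$ with $d\le N^{-\eta}$ tends to $0$. This proves the first statement.

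By Proposition~\ref{prop:sums}(3), the isotropic vectors with $|r|>1$ or with $r\notin\E r_{g(r)}$ contribute $\ll\LL$ to $\Av y$. For all other isotropic vectors, $r$ lies on one of the lines $Kr_g$, and there are at most $\tau(N)$ such lines.

Fix one line $V$ and put $M_u=(V\oplus K)\cap\La_u$. The number $t=|\det M_u|=\det(L\cap V^\perp)$ does not depend on $u$. If $M_u$ has a primitive isotropic vector $e=(r,c)$ with $|r|\le1$, then $t$ is the norm of the ideal $(e,M_u)$, so $t\le|c|^2\le N$. We claim that the line $V$ contributes $\ll t^{-1/2}\log N$ to $\Av y$.

Let $g_0$ be the largest integer dividing the form on $M_u$. Divide the form by $g_0$ and put $t_0=t/g_0^2$. The entries of a Gram matrix now generate $\E$ or $\theta\E$. So the discriminant module is a cyclic module plus a summand of order at most $3$, and $M_u$ has $\ll t_0^{1/2}$ unimodular overlattices. These overlattices define principally polarized abelian surfaces $B$, which are quotients of the abelian subvariety of $A_u$ with lattice $M_u$. Both $g_0$ and this construction depend only on that polarized subvariety with its $\E$-action. They are therefore compatible with Galois conjugation.

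Each $B$ admits an isogeny from $E^2$ of degree $N^{O(1)}$, so $h_F(B)\ll\log N$. Masser's matrix lemma \cite{Aut} says that the inverse squared length of a shortest period, averaged over the conjugates of $B$, is $\ll\max(1,h_F(B))$.

For the rescaled form write $(e,M_u)=\delta\E$, so that $|\delta|^2=t_0$. Then $M_u+\E e/\delta$ is one of the unimodular overlattices. Its period $e/\delta$ has squared length $\ll|r|^2/(g_0t_0)$. Hence the contribution of $V$ is
\[
\ll t_0^{1/2}(g_0t_0)^{-1}\log N=t^{-1/2}\log N,
\]
as claimed.

For two distinct lines, the lattices $L\cap V^\perp$ and $L\cap V'^\perp$ generate a sublattice of finite index in $L$, and their intersection is integral. It follows that $tt'\ge\det L=N$. So at most one line has $t<\sqrt N$, and if that line contributes, then $t\ge t(S)$. The other lines together contribute $\ll\tau(N)N^{-1/4}\log N\ll1$.
\end{proof}

\section{Modular variety}

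Choose generators $\phi_1,\dots,\phi_m$ of the coordinate ring of $\M$ over $\Q$. We take each to be an invariant with integer coefficients divided by a power of the discriminant. For a place $p\le\infty$ and an embedding at that place, put
\[
\lambda_p(S)=\log\max(1,|\phi_1(S)|_p,\dots,|\phi_m(S)|_p).
\]
Let $\bar\lambda_p$ be the mean of $\lambda_p(S)$ over all embeddings. Then $h(S)=\sum_{p\le\infty}\bar\lambda_p$ is a Weil height, and $\bar\lambda_p=0$ for every prime which is not bad.

The Faltings height is bounded linearly in terms of the theta height \cite{Paz}, and the theta constants define a morphism on a finite cover of $\M$. So Lemma~\ref{lem:height} gives
\begin{equation}\label{eq:lower}
h(S)\gg\log N.
\end{equation}

\begin{lemma}\label{lem:local}
There is a positive integer $B$, independent of $S$ and $p$, such that
\[
\lambda_p(S_u)\ll\bigl(v_p(B)+k_p(u)\bigr)\log p,\qquad
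\lambda_\infty(S_u)\ll1+y(u)+\log^+(1/d(u)).
\]
\end{lemma}

\begin{proof}
Work over the integers of a number field over which $E$ has good reduction everywhere. Add a level structure of level $3$ or $4$, chosen prime to $p$, and invert that level. Let $\mathcal X$ be the closure of the generic fibre in the moduli scheme of our fivefolds. It is of finite type. The scheme $\mathcal Z$ of roots is finite and unramified over $\mathcal X$ \cite[Section 2]{KR}. Let $\mathcal I$ be its zeroth Fitting ideal.

The $\phi_j$ are regular on the generic fibre away from the image of $\mathcal Z$. So there are integers $B$ and $C_1$ such that $B\mathcal I^{C_1}\phi_j$ is regular on $\mathcal X$ for all $j$. The pullback of $\mathcal Z$ to the $O$-point $A_u$ is $\coprod_f{\rm Spec}(O/\mathfrak a_f)$, with a bounded number of components. The pullback of $\mathcal I$ is $\prod_f\mathfrak a_f$. The first bound follows.

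On $\D$, the $\phi_j$ are meromorphic with poles along the mirrors. This gives the second bound over any compact subset of $X$. Near the cusp, use the basis from the proof of Lemma~\ref{lem:disc}, and write the period vector as $z+e'+we$ with $z\in\C^3$ bounded. Then $y=-|z|^2-2\,{\rm Re}\,w$. For a suitable constant $c_0>0$, the pair $(z,e^{c_0w})$ gives toroidal coordinates, in which the algebraic functions $\phi_j$ are meromorphic. Their poles lie on the boundary and on the mirrors $z_i=a$ with $a\in\E$. We have $|z_i-a|^2\ge yd$, and $-\log|e^{c_0w}|\ll y$. The second bound follows.
\end{proof}

\begin{proof}[The proof of Theorem~\ref{th:main}]
Let $s$ be the number of bad primes. The sum of $(\log p)/p$ over any $s$ primes is $\ll\log(s+2)$. So Lemma~\ref{lem:local} and Proposition~\ref{prop:finite} give
\begin{equation}\label{eq:upper}
\sum_{p<\infty}\bar\lambda_p\ll\LL\log(s+2)+sN^{-\kappa}\log N.
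\end{equation}
It suffices to prove that for non-cyclic $S$,
\begin{equation}\label{eq:goal}
\sum_{p<\infty}\bar\lambda_p\gg\log N.
\end{equation}
Indeed, \eqref{eq:upper} then gives either $s\gg N^\kappa$ or $\log(s+2)\gg(\log N)/\LL$.

By Lemma~\ref{lem:local} and Proposition~\ref{prop:infinite},
\[
\bar\lambda_\infty\ll\bigl(t(S)^{-1/2}+o(1)\bigr)\log N.
\]
Hence there is an absolute constant $T$ such that \eqref{eq:goal} follows from \eqref{eq:lower} whenever $t(S)>T$.

Suppose now that $t(S)\le T$. The primitive sublattices of rank $2$ with $0<|\det M|\le T$ form finitely many $\Gamma$-orbits. So $S$ lies on one of a fixed finite set of modular curves $Z\subset X$, each of which is the image of a disc $\D(M)$. These are closed algebraic curves. They are defined over $\overline\Q$, since each contains infinitely many points with rational periods. Since $S$ is not cyclic, Lemma~\ref{lem:disc} shows that $Z$ meets $X\setminus\M$.

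On the smooth projective model of $Z$, choose a point $P$ above $Z\setminus\M$. Choose a nonconstant rational function $\psi$, defined over $\overline\Q$, whose only pole is $P$. Evaluate $\psi$ at a point above $S$. The $\phi_j$ are algebraic over $\overline\Q(\psi)$, so
\[
h(S)\ll h(\psi(S))+1.
\]

The function $\psi$ is regular on the normalization of $Z\cap\M$, so it is integral over $\overline\Q[\phi_1,\dots,\phi_m]$. Hence the finite places contribute $\ll1+\sum_{p<\infty}\bar\lambda_p$ to $h(\psi(S))$.

The variety $X$ and the divisor $X\setminus\M$ are defined over $K$. So each conjugate of $\psi$ over $K$ has its only pole above a point of $X\setminus\M$, and in particular it is bounded near the cusps. Near that pole, its absolute value is bounded by a fixed negative power of the distance to the mirrors. By Proposition~\ref{prop:infinite}, the infinite places contribute $\ll1+\Av\log^+(1/d)=o(\log N)$.

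There are only finitely many pairs $(Z,\psi)$, so the implied constants are absolute. Together with \eqref{eq:lower}, these bounds prove \eqref{eq:goal}, and with it the theorem.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ach} J. Achter, Arithmetic Torelli maps for cubic surfaces and threefolds, Trans. Amer. Math. Soc. 366 (2014).
\bibitem{ACT} D. Allcock, J. Carlson, D. Toledo, The complex hyperbolic geometry of the moduli space of cubic surfaces, J. Algebraic Geom. 11 (2002).
\bibitem{Aut} P. Autissier, Un lemme matriciel effectif, Math. Z. 273 (2013).
\bibitem{BIR} M. Baker, S.-I. Ih, R. Rumely, A finiteness property of torsion points, Algebra Number Theory 2 (2008).
\bibitem{Bol} V. Bolbachan, Periods of cubic surfaces with the automorphism group of order 54, arXiv preprint (2020).
\bibitem{BHY} J. Bruinier, B. Howard, T. Yang, Heights of Kudla--Rapoport divisors and derivatives of $L$-functions, Invent. Math. 201 (2015).
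\bibitem{Cam} F. Campagna, Effective bounds on differences of singular moduli that are $S$-units, arXiv:2102.06396.
\bibitem{CT} J. Carlson, D. Toledo, Cubic surfaces with special periods, Proc. Amer. Math. Soc. 141 (2013).
\bibitem{GZ} B. Gross, D. Zagier, On singular moduli, J. Reine Angew. Math. 355 (1985).
\bibitem{Hab} P. Habegger, Singular moduli that are algebraic units, Algebra Number Theory 9 (2015).
\bibitem{HP} P. Habegger, F. Pazuki, Bad reduction of genus 2 curves with CM jacobian varieties, Compos. Math. 153 (2017).
\bibitem{Hen} K. Henriot, Nair--Tenenbaum bounds uniform with respect to the discriminant, Math. Proc. Cambridge Philos. Soc. 152 (2012); erratum, 157 (2014).
\bibitem{HMR} S. Herrero, R. Menares, J. Rivera-Letelier, There are at most finitely many singular moduli that are $S$-units, Compos. Math. 160 (2024).
\bibitem{KR} S. Kudla, M. Rapoport, Special cycles on unitary Shimura varieties II: global theory, J. Reine Angew. Math. 697 (2014).
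\bibitem{Lan} H. Lange, Produkte elliptischer Kurven, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1975).
\bibitem{Mes} W. Messing, The crystals associated to Barsotti--Tate groups, Lecture Notes in Math. 264, Springer (1972).
\bibitem{NT} Y. Nakkajima, Y. Taguchi, A generalization of the Chowla--Selberg formula, J. Reine Angew. Math. 419 (1991).
\bibitem{Paz} F. Pazuki, Theta height and Faltings height, Bull. Soc. Math. France 140 (2012).
\bibitem{RV} F. Rodriguez Villegas, Explicit models of genus 2 curves with split CM, arXiv:math/0612666.
\end{thebibliography}
\end{document}
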